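\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\Av{\mathbb A}
\def\g{\mathfrak g}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cV{\mathcal V}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator*{\mean}{mean}

\title{Polynomial Mixing for Time-Changes of Nilflows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study smooth time-changes of nilflows on compact nilmanifolds of arbitrary step. For almost every nilflow, we prove that each smooth time-change is either smoothly trivial or mixing of all orders with a power law decay of correlations. For special flows over skew-shifts of $\T^d$, $d\ge3$, this decay holds at every Diophantine frequency, unless the roof is cohomologous to a function of the first two coordinates. Mixing comes from the stretching of ergodic integrals, which we bound from below by $T^{1/2-\epsilon}$ outside a set of polynomially small measure. No renormalization is known for higher step nilflows. We replace it by a Margulis function built from square functions along a parabola.
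\end{abstract}

\maketitle

\section{Introduction}

This paper is about the speed at which time-changes of nilflows mix. We show that for almost every nilflow, in any dimension and any step, a smooth time-change is either smoothly trivial or polynomially mixing of all orders.

A power law for correlations is expected to be typical of parabolic flows. For time-changes of horocycle flows, mixing is due to Marcus \cite{Ma} and the power law to Forni and Ulcigrai \cite{FU}. The latter was extended to unipotent flows on semisimple quotients by Ravotti \cite{Ra2}, and to all orders by Kanigowski and Ravotti \cite{KR}. In these cases the unperturbed flow already shears transverse arcs along its orbits. A nilflow has a toral factor and is not even weak mixing \cite{AGH}, so the shear must be created by the time-change. Its size is an ergodic integral, and one needs \emph{lower} bounds for this integral at most points.

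Avila, Forni and Ulcigrai \cite{AFU} proved that, within a dense class, the non-trivial time-changes of a uniquely ergodic Heisenberg nilflow are mixing. They asked whether this holds for all smooth time-changes, on more generators and in higher step, and they conjectured that under a Diophantine condition the decay is polynomial. Their theorem was extended to quasi-abelian filiform nilflows by Ravotti \cite{Ra1} and to all nilflows by Avila, Forni, Ravotti and Ulcigrai \cite{AFRU}, again for dense classes. These proofs give no rate. Quantitative mixing in higher step is Problem~3 of \cite{AFRU}; see also \cite{KL}.

The rates in the literature are due to Forni and Kanigowski \cite{FK1} and concern the three-dimensional Heisenberg group. For generic time-changes they obtain a power law when the frequency is of bounded type, and the slower rate $\exp(-(\log t)^{a})$, $a<1/2$, for almost every frequency. In the bounded type case they also prove multiple mixing \cite{FK2}. Their method rests on the renormalization of \cite{FF1}, which has no known analogue in higher step. They state in \cite{FK1} the expectation that non-trivial time-changes of all nilflows have polynomial decay.

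Theorem~\ref{thm:main} confirms this for almost every nilflow, with no restriction on the smooth time-change and for correlations of every order. Theorem~\ref{thm:skew} gives explicit examples. Our exponents depend on the flow and we do not estimate them. In particular we do not determine the spectral type.

Let us describe the mechanism. Let $X$ generate the nilflow, and choose $Y$ such that $Z=[Y,X]$ is central. If we move the initial point by $sY$ and the generator by $\sigma Y$, an eigenfunction of $Z$, read along the orbit, is essentially multiplied by $e^{i\omega(st+\sigma t^2/2)}$. As a function of $(s,\sigma)$, an ergodic integral therefore has its frequencies near a parabola. The orthogonality of Fefferman and C\'ordoba \cite{Fe,Co} then bounds fourth order quantities at one time scale by those at smaller scales. This bound holds \emph{conditionally} on the digits of $(s,\sigma)$ which matter at the smaller scales. We turn it into a drift inequality of the kind introduced by Eskin, Margulis and Mozes \cite{EMM}. As in the renormalizable setting \cite{At}, the drift implies that, up to a polynomially small set, every orbit has a positive proportion of good scales. At a good scale the ergodic integral is H\"older in time and oscillates by a definite amount. Its level sets are thus mean porous in the sense of Koskela and Rohde \cite{KoR}, and this gives a power saving. The comparison of square functions at consecutive scales is inspired by the high-low method of Guth, Maldague and Wang \cite{GMW}.

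The passage from averages over time to a fixed time adapts the use of the cocycle identity in \cite{AFU}. The reduction to quotient nilmanifolds follows the plan of \cite{Ra1,AFRU}. Multiple mixing is obtained from shearing and the Cauchy--Schwarz inequality, an approach also used in \cite{KR}.

\subsection*{Outline}
Section~\ref{sec:def} contains the definitions and the statements. The Margulis function is constructed in Section~\ref{sec:margulis}, and used in Section~\ref{sec:stretch} to prove that ergodic integrals stretch. In Section~\ref{sec:mixing} we deduce polynomial mixing and lift it to central extensions. Section~\ref{sec:cohom} solves the cohomological equation when there is no stretching. The main theorems are assembled in Section~\ref{sec:proofs}.

\section{Definitions and main results}\label{sec:def}

\subsection{Nilflows and time-changes}
Let $G$ be a connected, simply connected nilpotent Lie group of step $k$, and let $\g=\g_1\supset\dots\supset\g_k\supset\{0\}$ be the descending central series of its Lie algebra. Let $\Gamma$ be a lattice, $M=\Gamma\backslash G$, and let $\vol$ be the Haar probability on $M$. We view elements of $\g$ as vector fields on $M$. The \emph{nilflow} of $X\in\g$ is $\phi_t(x)=x\exp(tX)$. We write
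\[
S_Jf(x)=\int_J f(\phi_tx)\,dt,\qquad S_Tf(x)=\int_0^Tf(\phi_tx)\,dt .
\]
Two functions are \emph{smoothly cohomologous} if their difference is $Xv$ with $v\in C^\infty(M)$.

For a positive $\tau\in C^\infty(M)$, the \emph{time-change} $h=h^\tau$ is the flow of $X/\tau$. Thus
\[
h_u(x)=\phi_{T(x,u)}(x),\qquad\text{where}\quad S_{T(x,u)}\tau(x)=u .
\]
It preserves the probability $\mu$ proportional to $\tau\vol$. If $\tau-\tau'=Xv$, then $x\mapsto h^{\tau'}_{v(x)}(x)$ is a diffeomorphism which conjugates $h^\tau$ to $h^{\tau'}$. When $\phi$ is uniquely ergodic so are both time-changes, and this map matches their measures. We call $h^\tau$ \emph{smoothly trivial} if $\tau$ is smoothly cohomologous to a constant. For Diophantine $X$ and $k\ge2$ there are infinitely many independent obstructions to triviality \cite{FF2}.

\subsection{Polynomial mixing}

\begin{defn}
The flow $h$ is \emph{polynomially mixing of all orders} if for every $m\ge1$ there are $C,\delta>0$ such that
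\begin{equation}\label{eq:polymix}
\Big|\int\prod_{i=0}^mF_i\circ h_{u_i}\,d\mu-\prod_{i=0}^m\int F_i\,d\mu\Big|\le C\Delta^{-\delta}\prod_{i=0}^m\|F_i\|_{C^1}
\end{equation}
for all $F_i\in C^1(M)$ and all times with $u_{i}-u_{i-1}\ge\Delta\ge1$.
\end{defn}

\begin{thm}[Polynomial mixing]\label{thm:main}
Let $M$ be a compact nilmanifold of step $k\ge2$. There is a set of full Lebesgue measure of $X\in\g$ for which the following conditions are equivalent, for every positive $\tau\in C^\infty(M)$:
\begin{enumerate}
\item $h^\tau$ is not smoothly trivial;
\item $h^\tau$ is weak mixing;
\item $h^\tau$ is mixing;
\item $h^\tau$ is polynomially mixing of all orders.
\end{enumerate}
\end{thm}

\subsection{Special flows over skew-shifts}
The \emph{skew-shift} of frequency $\alpha$ on $\T^d$ is
\[
\mathsf T_\alpha(x_1,\dots,x_d)=(x_1+\alpha,\ x_2+x_1,\ \dots,\ x_d+x_{d-1}).
\]
The \emph{special flow} under a smooth roof $\Phi>0$ is the vertical flow on the quotient of $\T^d\times\R$ by $(x,u+\Phi(x))\sim(\mathsf T_\alpha x,u)$. Two roofs are smoothly cohomologous if they differ by $v\circ\mathsf T_\alpha-v$ with $v$ smooth. The number $\alpha$ is \emph{Diophantine} if $|q\alpha-p|\ge cq^{-N}$ for some $c,N>0$ and all integers $p$ and $q\ge1$.

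\begin{thm}[Special flows]\label{thm:skew}
Let $d\ge3$, let $\alpha$ be Diophantine, and let $\Phi\in C^\infty(\T^d)$ be positive. Either $\Phi$ is smoothly cohomologous to a function of $(x_1,x_2)$, or the special flow is polynomially mixing of all orders. For almost every $\alpha$ and all $d\ge2$, the same holds with a constant in place of a function of $(x_1,x_2)$.
\end{thm}

\noindent{\bf Example.} For $d\ge3$ and any Diophantine $\alpha$, such as $\sqrt2$, the roof $2+\sin(2\pi x_d)$ gives a flow which is polynomially mixing of all orders. Indeed, the functions $\sin(2\pi x_d)\circ\mathsf T_\alpha^n$ are orthogonal to each other and to all functions of $(x_1,x_2)$, which excludes the first alternative.

\subsection{Stretch of ergodic integrals}
The estimate behind both theorems is a version, for time-changed flows, of the following one.

\begin{thm}[Stretch]\label{thm:stretch}
For almost every $X\in\g$ the following holds. If $g\in C^\infty(M)$ is not smoothly cohomologous to a constant, then for every $\epsilon>0$ there are $C,\delta>0$ such that
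\[
\vol\{x:\ |S_Tg(x)-z|\le T^{1/2-\epsilon}\}\le CT^{-\delta}\qquad\text{for all }T\ge1,\ z\in\C .
\]
\end{thm}

The exponent $1/2$ cannot be increased, by Lemma~\ref{lem:L2} below. In particular a smooth function which is a measurable coboundary is a smooth one, as was shown in the Heisenberg case in \cite{AFU}.

\smallskip
\noindent{\bf Questions.}

a) Can the exponents in Theorem~\ref{thm:main} be chosen independent of $\tau$?

b) Does Theorem~\ref{thm:main} hold for every Diophantine nilflow?

c) Do non-trivial time-changes in higher step have Lebesgue spectrum?

\subsection{Central characters and Diophantine conditions}
Let $k\ge2$. The \emph{central torus} $\exp\g_k/(\Gamma\cap\exp\g_k)$ acts on $M$, and the quotient $M'$ is a nilmanifold of step $k-1$. We identify its characters with a lattice of linear forms $\nu$ on $\g_k$. A smooth function splits as $f=\sum f_\nu$, where $Zf_\nu=i\nu(Z)f_\nu$ for $Z\in\g_k$. Each $C^r$ norm of $f_\nu$ decays faster than any power of $|\nu|$, and $f_0$ is a function on $M'$.

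Given $X$ and $Y\in\g_{k-1}$, we always write $Z=[Y,X]$ and $\omega(\nu)=\nu(Z)$. Since $Z$ is central,
\begin{equation}\label{eq:comm}
\phi_t(x\exp sY)=\phi_t(x)\exp(sY+stZ),\qquad Y(f\circ\phi_t)=(Yf+tZf)\circ\phi_t .
\end{equation}
Let $\cF$ be the space of smooth $g$ such that $g_\nu=0$ whenever $\omega(\nu)=0$. It contains $Zf$ for every smooth $f$. We set
\[
\cV(f)=\limsup_{T\to\infty}T^{-1/2}\|S_Tf\|_{L^2(\vol)} .
\]
By orthogonality, $\cV(f)\ge\cV(f_\nu)$.

A \emph{horizontal character} is a linear form $\chi$ on $\g$ which vanishes on $\g_2$ and is integral on $\log\Gamma$. We use two conditions, each for some integer $N$:
\begin{itemize}
\item[(D1)] $\operatorname{dist}(\chi(X),\Z)\ge N^{-1}|\chi|^{-N}$ for all horizontal characters $\chi\ne0$;
\item[(D2)] $|Z|\le N$, and $|\omega(\nu)|\ge N^{-1}|\nu|^{-N}$ whenever $\omega(\nu)\neq0$.
\end{itemize}

We recall a theorem of Green and Tao \cite[Theorem 1.16]{GT}. Suppose that for some $x$ and some Lipschitz $f$ the mean of $f$ over $\phi_1x,\dots,\phi_nx$ differs from $\int f$ by more than $\vartheta\|f\|_{\rm Lip}$, where $\vartheta<1/2$. Then there is a horizontal character $\chi\ne0$ with $|\chi|\le \vartheta^{-C}$ and $\operatorname{dist}(\chi(X),\Z)\le\vartheta^{-C}/n$, where $C$ depends only on $M$. Hence, under (D1), the maps $\phi_n$, $n\geq1$, are uniquely ergodic, and there is $\delta_0\in(0,1)$ such that
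\begin{equation}\label{eq:GT}
\Big|S_Jf(x)-|J|\int f\,d\!\vol\Big|\le C|J|^{1-\delta_0}\|f\|_{C^1}
\end{equation}
for all $x$ and all intervals $J$.

The letters $C$ and $\delta$ denote positive constants which may change from line to line.

\section{A Margulis function}\label{sec:margulis}

In \S\S\ref{sec:actions}--\ref{sec:drift} all constants $C$ are absolute.

\subsection{Two actions of the plane}\label{sec:actions}
Fix $Y\in\g_{k-1}$. For $\xi=(x,X)\in M\times\g$ we write $\phi_t(\xi)=x\exp(tX)$, and we regard $S_Jf$ as a function of $\xi$. We let $p=(s,\sigma)\in\R^2$ act in one of two ways.
\begin{itemize}
\item[(I)] $p\cdot(x,X)=(x\exp(sY),\,X+\sigma Y)$. In this case we put $Y'=0$.
\item[(II)] $p\cdot(x,X)=(x\exp(sY+\sigma Y'),\,X)$. Here $X$ is fixed, and $Y'\in\g$ is assumed to satisfy $[Y',X]=Y$ and $[Y',Y]=0$.
\end{itemize}
The second action is needed only for skew-shifts. In both cases $Z$ is constant along orbits, and the Baker--Campbell--Hausdorff formula gives
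\begin{equation}\label{eq:parabola}
\phi_t(p\cdot\xi)=\phi_t(\xi)\exp\big(\sigma Y'+(s+\sigma t)Y+(st+\sigma t^2/2)Z\big).
\end{equation}

The \emph{spectrum} of a bounded function is the support of its Fourier transform, normalized so that $e^{i\eta y}$ has spectrum $\{\eta\}$. Let $R\geq 1$ be a power of $2$, and put $\Lambda=4R^2$.

\begin{defn}
A continuous function $f$ on $M$ is \emph{$R$-admissible} if $|f|\le1$, if $f(x\exp rZ)=e^{i\omega r}f(x)$ for some $\omega$ with $R^{-1}\le|\omega|\le R$, and if $(y,y')\mapsto f(x\exp(yY+y'Y'))$ has spectrum in $[-R,R]^2$ for every $x$.
\end{defn}

For such $f$, by \eqref{eq:parabola}, the spectrum of $p\mapsto f(\phi_t(p\cdot\xi))$ consists of points
\begin{equation}\label{eq:spec}
(\omega t+\eta,\ \omega t^2/2+\eta t+\eta'),\qquad|\eta|,|\eta'|\le R .
\end{equation}
With $a=t+\eta/\omega$, such a point is $(\omega a,\omega a^2/2+e)$, where $|a-t|\le R^2$ and $|e|\le2R^3$.

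Let $w$ be the convolution of the Cauchy density with an even Schwartz probability density whose spectrum lies in $[-1,1]$. Then $w$ has spectrum in $[-1,1]$ and is comparable to $(1+s^2)^{-1}$. Define
\[
\Av_{\kappa_1,\kappa_2}F(\xi)=\iint F\big((s/\kappa_1,\sigma/\kappa_2)\cdot\xi\big)\,w(s)w(\sigma)\,ds\,d\sigma,\qquad \Av_\kappa=\Av_{\kappa,\kappa^2}.
\]
We need three elementary properties.
\begin{itemize}
\item[(A1)] If $F\ge0$ and $\kappa'\ge\kappa$, then $\Av_\kappa\Av_{\kappa'}F\le C\Av_\kappa F$.
\item[(A2)] Let $F\ge0$ and let $Q\subset\R^2$ be a box with sides $\kappa^{-1}$ and $\kappa^{-2}$. For $p\in Q$, both the supremum over $p'\in Q$ of $\Av_\kappa F(p'\cdot\xi)$ and the mean over $p'\in Q$ of $F(p'\cdot\xi)$ are at most $C\Av_\kappa F(p\cdot\xi)$.
\item[(A3)] If $p\mapsto F(p\cdot\xi)$ is bounded, continuous and has spectrum in the box $[-D\kappa,D\kappa]\times[-D\kappa^2,D\kappa^2]$, with $D\ge1$, then $|F(\xi)|^2\le CD^2\Av_\kappa|F|^2(\xi)$.
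\end{itemize}
The first two are immediate for the Cauchy density. For the third, reproduce $F$ by a rescaled Schwartz kernel and apply Cauchy--Schwarz.

\subsection{Orthogonality}
A \emph{dyadic interval} is an interval $[i2^j,(i+1)2^j)$ with $i,j\in\Z$. An ordered pair of dyadic intervals of equal length is \emph{separated} if the first lies to the left of the second and is not adjacent to it.

\begin{lemma}\label{lem:orth}
Let $f,f'$ be $R$-admissible, and let $\mathcal P$ be a set of separated pairs of intervals of length $\rho$ in $[-H,H)$. If $\rho^2\ge\Lambda^2\max(1,\kappa_2,H\kappa_1)$, then
\[
\Av_{\kappa_1,\kappa_2}\Big|\sum_{(U,V)\in\mathcal P}S_Uf\,\overline{S_Vf'}\Big|^2\le C\sum_{(U,V)\in\mathcal P}\Av_{\kappa_1,\kappa_2}\big(|S_Uf|^2|S_Vf'|^2\big).
\]
\end{lemma}

\begin{proof}
Let $\omega,\omega'$ be the frequencies of $f,f'$. The weight of $\Av_{\kappa_1,\kappa_2}$ has spectrum in $[-\kappa_1,\kappa_1]\times[-\kappa_2,\kappa_2]$. Suppose that the terms of $(U,V)$ and $(U_1,V_1)$ are not orthogonal for this weight. By \eqref{eq:spec} there are $a,b,a_1,b_1$, within $R^2$ of $U,V,U_1,V_1$ respectively, such that
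\[
|\omega(a-a_1)-\omega'(b-b_1)|\le\kappa_1,\qquad|\omega(a^2-a_1^2)-\omega'(b^2-b_1^2)|\le2\kappa_2+16R^3 .
\]
Multiply the first expression by $b+b_1$, whose modulus is at most $4H$, and subtract it from the second. We get
\[
|\omega|\,|a-a_1|\,(b+b_1-a-a_1)\le2\kappa_2+16R^3+4H\kappa_1 .
\]
The pairs are separated and $\rho\ge4R^2$, so $b+b_1-a-a_1\ge\rho$. As $|\omega|\ge1/R$, the hypothesis on $\rho$ gives $|a-a_1|\le2\rho$. Multiplying by $a+a_1$ instead, we find $|b-b_1|\le2\rho$. Each term is thus orthogonal to all but a bounded number of the others, and the lemma follows.
\end{proof}

\subsection{The drift inequality}\label{sec:drift}
From now on $\lambda,r,\ell$ are powers of $2$, while $\kappa\ge1$ and $H$ are powers of $4$. The intervals $I,J,U,V$ in this subsection are dyadic. For $r\le|I|$ consider the square function
\[
\cE_{ff'}(I,r)=\frac1{|I|}\sum_{J\subset I,\ |J|=r}S_Jf\,\overline{S_Jf'} .
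\]
We expand it by the Whitney decomposition of $J\times J$, as in \cite{TVV}. A \emph{Whitney pair} is a separated pair whose parents are adjacent. An interval belongs to a bounded number of such pairs. For $\Lambda\le\lambda<r\le|I|$ let
\[
d_{ff'}(I,r,\lambda)=\frac1{|I|}\sum S_Uf\,\overline{S_Vf'},
\]
where the sum is over the Whitney pairs $(U,V)$ of length $\lambda$ contained in a common $J\subset I$ of length $r$. Let $\cN_{ff'}(I,r)$ be the same sum taken over ordered pairs of equal or adjacent intervals of length $\Lambda$. Then $|\cN_{ff'}|\le3\Lambda\|f\|_\infty\|f'\|_\infty$, and for $\Lambda\le r\le|I|$
\begin{equation}\label{eq:whitney}
\cE_{ff'}(I,r)=\cN_{ff'}(I,r)+\sum_{\Lambda\le\lambda<r}\Big(d_{ff'}(I,r,\lambda)+\overline{d_{f'f}(I,r,\lambda)}\Big).
\end{equation}

Fix two $R$-admissible functions $f_1,f_2$. For $\Lambda\le\lambda<\ell\le H$ put
\[
q(H,\ell,\lambda)=\mean_{I\subset[-H,H),\ |I|=\ell}\ \sum_{\lambda<r\le\ell}\ \sum_{i,j=1}^2|d_{f_if_j}(I,r,\lambda)|^2 ,
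\]
and put $q=0$ otherwise. By \eqref{eq:whitney} and Cauchy--Schwarz, for $\Lambda\le r\le\ell\le H$,
\begin{equation}\label{eq:energy}
\mean_{I\subset[-H,H),\ |I|=\ell}\cE_{f_if_i}(I,r)^2\le C\Lambda^2+C\sum_{\lambda<r}\Big(\frac\ell\lambda\Big)^{1/4}q(H,\ell,\lambda).
\end{equation}
Our Margulis function, with values in $[0,\infty]$, is
\begin{equation}\label{eq:M}
\cM_\kappa=\sum_{H\ge\kappa}\ \sum_{\ell\le H}\ \sum_{\lambda\le\Lambda\sqrt{\kappa H}}\Big(\frac H\kappa\Big)^{1/8}\Big(\frac\ell H\Big)^{1/2}\Big(\frac\ell\lambda\Big)^{1/4}\Av_\kappa q(H,\ell,\lambda).
\end{equation}
The cut-off in $\lambda$ retains exactly the terms to which Lemma~\ref{lem:orth} cannot usefully be applied at scale $\kappa$. The weights make them fade as $\kappa$ grows.

\begin{prop}\label{prop:drift}
For every power $L\geq4$ of $4$ and every $X$,
\[
\Av_\kappa\cM_{L\kappa}\le CL^{-1/8}\cM_\kappa+C\Lambda^3,\qquad\int_M\cM_1(x,X)\,d\!\vol(x)\le C\Lambda^3 .
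\]
\end{prop}

\begin{proof}
We will use the two sums
\begin{gather}
\sum_{\ell>\lambda}\Big(\frac\ell H\Big)^{1/2}\Big(\frac\ell\lambda\Big)^{1/4}\frac\lambda\ell\log\frac{2\ell}\lambda\le C\Big(\frac\lambda H\Big)^{1/2},\label{eq:sum1}\\
\sum_{H\ge\kappa}\Big(\frac H\kappa\Big)^{1/8}\sum_{\lambda\le\Lambda\sqrt{\kappa H}}\Big(\frac\lambda H\Big)^{1/2}\le C\Lambda^{1/2}.\label{eq:sum2}
\end{gather}
By (A1), it is enough to bound the sum which defines $\cM_{L\kappa}$ with $\Av_{L\kappa}$ replaced by $\Av_\kappa$. Given $H\ge L\kappa$, let $\rho=\Lambda\sqrt{\kappa H}$. The terms with $\lambda\le\rho$ contribute at most $L^{-1/8}\cM_\kappa$.

Suppose that $\lambda>\rho$. In $d_{f_if_j}(I,r,\lambda)$, cut both intervals of each Whitney pair into intervals of length $\rho$. This produces distinct separated pairs, and Lemma~\ref{lem:orth} applies with $(\kappa_1,\kappa_2)=(\kappa,\kappa^2)$. Therefore
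\begin{align*}
\Av_\kappa|d_{f_if_j}(I,r,\lambda)|^2&\le C\frac{\lambda^2}{\ell^2}\sum_{(U,V)}\Av_\kappa\big(\cE_{f_if_i}(U,\rho)\,\cE_{f_jf_j}(V,\rho)\big)\\
&\le C\,\frac\lambda\ell\ \mean_{U\subset I,\ |U|=\lambda}\Av_\kappa\big(\cE_{f_1f_1}(U,\rho)^2+\cE_{f_2f_2}(U,\rho)^2\big).
\end{align*}
Sum over $r$, average over $I$, and apply \eqref{eq:energy} to intervals of length $\lambda$:
\[
\Av_\kappa q(H,\ell,\lambda)\le C\,\frac\lambda\ell\log\frac{2\ell}\lambda\,\Big(\Lambda^2+\sum_{\lambda'<\rho}\Big(\frac\lambda{\lambda'}\Big)^{1/4}\Av_\kappa q(H,\lambda,\lambda')\Big).
\]
By \eqref{eq:sum1}, the terms with $\lambda>\rho$ contribute at most
\[
C\sum_{H\ge L\kappa}\Big(\frac H{L\kappa}\Big)^{1/8}\sum_{\lambda\le\Lambda\sqrt{L\kappa H}}\Big(\frac\lambda H\Big)^{1/2}\Big(\Lambda^2+\sum_{\lambda'<\rho}\Big(\frac\lambda{\lambda'}\Big)^{1/4}\Av_\kappa q(H,\lambda,\lambda')\Big).
\]
The part involving $\Lambda^2$ is at most $C\Lambda^3$ by \eqref{eq:sum2}. The rest is $CL^{-1/8}$ times a sub-sum of $\cM_\kappa$, with $(\lambda,\lambda')$ in the role of $(\ell,\lambda)$. This proves the first inequality.

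Since $\vol$ is invariant under $x\mapsto x\exp(sY)$, the functions $\Av_1q$ and $\Av_{1/H,1}q$ have the same integral over $M$. Apply Lemma~\ref{lem:orth} with $(\kappa_1,\kappa_2)=(1/H,1)$ and $\rho=\Lambda$. Each $d_{f_if_j}(I,r,\lambda)$ splits into at most $C\ell\lambda/\Lambda^2$ products, each of modulus at most $\Lambda^2/\ell$. Hence $\Av_{1/H,1}q(H,\ell,\lambda)\le C\Lambda^2(\lambda/\ell)\log(2\ell/\lambda)$. The second inequality follows from \eqref{eq:sum1} and \eqref{eq:sum2}.
\end{proof}

\subsection{Good scales}\label{sec:good}
We now combine countably many Margulis functions, so as to control all smooth functions at once.

\begin{lemma}\label{lem:approx}
There are spaces $E_1\subset E_2\subset\cdots$ of continuous functions, depending only on $M,Y,Y'$, with the following properties.
\begin{enumerate}
\item $E_n$ is invariant under the central torus, $\dim E_n\le C^n$, and only characters with $|\nu|\le C2^n$ occur in $E_n$.
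\item If $f\in E_n$, then $(y,y')\mapsto f(x\exp(yY+y'Y'))$ has spectrum in $[-2^n,2^n]^2$.
\item Every smooth $g$ has approximants $g^{[n]}\in E_n$ such that $\|g-g^{[n]}\|_\infty$ decays faster than any exponential in $n$, and $(g^{[n]})_\nu=0$ whenever $g_\nu=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi_n$ be the spectral projection on $[0,4^n]$ of the elliptic operator $-\sum W_i^2$, where $(W_i)$ is a basis of $\g$. Let $\psi$ be a Schwartz function whose Fourier transform is supported in $[-1,1]$ and equals $1$ near $0$. Put
\[
P_nf(x)=\iint f\big(x\exp(2^{-n}(yY+y'Y'))\big)\psi(y)\psi(y')\,dy\,dy' .
\]
Both operators commute with the central torus. Take $E_n=\sum_{m\le n}P_m\Pi_mC^\infty(M)$ and $g^{[n]}=P_n\Pi_ng$. Then (2) is clear and (1) follows from Weyl's law. For (3), use Sobolev's inequality for $g-\Pi_ng$, and Taylor's formula for $g-P_ng$, noting that the moments of $\psi$ of positive order vanish.
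\end{proof}

Assume (D2), with a given $N$. In each character subspace of $E_n$ with $\omega(\nu)\ne0$, choose an Auerbach basis for the supremum norm, and let $\cB_n$ be the union of these bases. The elements of $\cB_n$ have norm $1$, and the coefficients of any $f$ in their span are at most $\|f\|_\infty$. They are $R_n$-admissible for $R_n=2^{Bn}$, where $B$ is an integer depending on $N$. Let $\Lambda_n=4R_n^2$. If $g\in\cF$, then $g^{[n]}$ and $g^{[n]}-g^{[n-1]}$ lie in the span of $\cB_n$.

\begin{lemma}\label{lem:L2}
If $f$ is in the span of $\cB_n$, then $\langle f\circ\phi_t,f\rangle=0$ for $|t|\ge\Lambda_n$. If $g\in\cF$, then $\cV(g-g^{[n]})\to0$, $\|S_Tg\|_{L^2}\le C\sqrt T$, and
\begin{equation}\label{eq:max}
\Big\|\max_{0\le t\le T}|S_tg|\Big\|_{L^2}\le C\sqrt T\log T\qquad(T\ge2).
\end{equation}
\end{lemma}

\begin{proof}
Different characters are orthogonal. For a single character, \eqref{eq:comm} shows that $y\mapsto(f\circ\phi_t\cdot\bar f)(x\exp yY)$ has spectrum in $\omega t+[-2R_n,2R_n]$. This set misses $0$ when $|t|\ge\Lambda_n$, and then the integral over $M$ vanishes. Hence $\|S_Tf\|_{L^2}^2\le2\Lambda_nT\|f\|_\infty^2$. Summing over the differences $g^{[n]}-g^{[n-1]}$ gives the next two claims. Finally, up to an interval shorter than $1$, $[0,t)$ is a union of dyadic intervals of distinct integer lengths. For each length, the maximum of $|S_Jg|$ over the dyadic $J\subset[0,T]$ of that length has $L^2$ norm at most $C\sqrt T$.
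\end{proof}

Let $\cM^{f_1,f_2}_\kappa$ be the function \eqref{eq:M} for $f_1,f_2\in\cB_n$ and $R=R_n$. Define
\[
\Psi_\kappa=1+\sum_{n\ge1}2^{-B'n}\sum_{f_1,f_2\in\cB_n}\cM^{f_1,f_2}_\kappa ,
\]
with $B'$ so large that $\sum2^{-B'n}(\#\cB_n)^2\Lambda_n^3<\infty$.

\begin{prop}\label{prop:LD}
There are a power $L$ of $4$ and constants $b,c>0$, depending only on $M,Y,Y',N$, with the following property. Call $j$ a \emph{good scale} for $\xi$ if $\Psi_{L^j}(\xi)\le b$. Let $0\le m<n$, and let $X$ satisfy {\rm(D2)} with constant $N$. Then the set of $(x,\sigma)\in M\times[0,1]$ such that $(0,\sigma)\cdot(x,X)$ has fewer than $c(n-m)$ good scales in $[m,n)$ has measure at most $b\,2^{-(n-m)/2}$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:drift}, $\Av_\kappa\Psi_{L\kappa}\le CL^{-1/8}\Psi_\kappa+b_0$ with $C$ absolute, and $\int_M\Psi_1\le b_0$, for a constant $b_0$. Fix $\xi=(x,X)$ with $\Psi_1(\xi)<\infty$. Give $[0,1)^2$ Lebesgue measure and the filtration by the grids of boxes with sides $L^{-j}$ and $L^{-2j}$. Let $\psi_j\geq1$ be the conditional expectation of $p\mapsto\Psi_{L^j}(p\cdot\xi)$ on the $j$-th grid. By (A2), these two functions agree up to an absolute factor. Again by (A2), if the absolute constant $L$ is large enough, then
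\[
\mathbb E(\psi_{j+1}\mid j\text{-th grid})\le\tfrac14\psi_j+b_1
\]
for a constant $b_1$. In particular $\mathbb E\psi_m\le C\Psi_1(\xi)+2b_1$.

Put $\gamma_j=1/2$ where $\psi_j>4b_1$, and $\gamma_j=1+b_1$ elsewhere. The right hand side above is at most $\gamma_j\psi_j$, so
\[
\mathbb E\prod_{j=m}^{n-1}\gamma_j^{-1}\le\mathbb E\Big(\psi_n\prod_{j=m}^{n-1}\gamma_j^{-1}\Big)\le\mathbb E\psi_m .
\]
Define $c$ by $(2+2b_1)^c=\sqrt2$. If $\psi_j\le4b_1$ for fewer than $c(n-m)$ indices, the product is at least $2^{(n-m)/2}$. For $b$ large, $\psi_j(p)\le4b_1$ implies that $j$ is good for $p\cdot\xi$. Apply Markov's inequality and integrate over $x$. The variable $s$ drops out by invariance of $\vol$.
\end{proof}

\begin{defn}\label{def:regular}
The pair $(X,Y)$ is \emph{regular} if (D1) and (D2) hold and, for one of the two actions, the following is true. For each $\epsilon\in\{\frac12,\frac13,\dots\}$ and all large $n$, with $m=\lfloor(1-\epsilon)n\rfloor$, the set $\Omega$ of $x$ such that $(x,X)$ has fewer than $c(n-m)$ good scales in $[m,n)$ satisfies
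\begin{equation}\label{eq:Omega}
\vol(\Omega)\le2^{-(n-m)/4}.
\end{equation}
The vector $X$ is \emph{regular} if there are finitely many regular pairs $(X,Y_i)$ such that, for every $\nu\ne0$, $\nu([Y_i,X])\ne0$ for some $i$.
\end{defn}

\begin{prop}\label{prop:regular}
Almost every $X\in\g$ is regular. Moreover, a pair $(X,Y)$ which satisfies {\rm(D1)} and {\rm(D2)} is regular whenever there is $Y'$ as in {\rm(II)}.
\end{prop}

\begin{proof}
Action (II) preserves $X$ and $\vol$, so the second claim is contained in Proposition~\ref{prop:LD}.

Let $(Y_i)$ be a rational basis of $\g_{k-1}$. The linear forms $X\mapsto\nu([Y_i,X])$ lie in a discrete subgroup of $\g^*$. For $\nu\ne0$ they do not vanish for all $i$, because $[\g_{k-1},\g]=\g_k$. By Borel--Cantelli, almost every $X$ satisfies (D1), satisfies (D2) for each $Y_i$, and is in the kernel of none of the non-zero forms.

Fix $Y=Y_i$ and $N$, and use action (I). The set of $X$ which satisfy (D2) with constant $N$ is a union of lines $X+\R Y$, and on it $\Psi_\kappa$ is a Borel function of $(x,X)$. By Proposition~\ref{prop:LD}, the set of $\sigma\in[0,1]$ for which \eqref{eq:Omega} fails at $X+\sigma Y$ has measure at most $b\,2^{-\epsilon n/4}$. This is summable in $n$. Borel--Cantelli and Fubini finish the proof.
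\end{proof}

\section{Stretch of ergodic integrals}\label{sec:stretch}

Throughout this section $(X,Y)$ is a fixed regular pair.

\subsection{Holes in the level sets}

\begin{lemma}\label{lem:holes}
Let $g\in\cF$ with $\cV(g)>0$. There are $\theta>0$ and $j_0$ with the following property. Let $j\ge j_0$ be a good scale for $(x,X)$, and let $\kappa=L^j$ and $z\in\C$. Then every interval of length $\kappa$ which contains $0$ has a subinterval of length $\theta\kappa$ on which $|S_tg(x)-z|\ge\theta\sqrt\kappa$.
\end{lemma}

\begin{proof}
We denote by $K_n$ quantities bounded by $C^n$, with $C$ independent of $n,j,x$. Let $I$ be one of the intervals $[0,\kappa/2)$ and $[-\kappa/2,0)$ which lies in the given interval.

By \eqref{eq:spec}, the functions $d_{ff'}$ which occur in $q(\kappa,\ell,\lambda)$, for $f,f'\in\cB_n$, satisfy the hypothesis of (A3) with $D=5R_n$. Hence $q(\kappa,\ell,\lambda)\le K_n\Av_\kappa q(\kappa,\ell,\lambda)$. Keep only the terms $H=\kappa$ in \eqref{eq:M}. Since $j$ is good, for every pair of elements of $\cB_n$ and every $\ell\le\kappa$ we get
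\begin{equation}\label{eq:goodq}
\sum_\lambda(\ell/\lambda)^{1/4}q(\kappa,\ell,\lambda)\le K_n(\kappa/\ell)^{1/2}
\end{equation}
at the point $(x,X)$. We claim that for $f$ in the span of $\cB_n$ with $\|f\|_\infty\le1$,
\begin{align}
|\cE_{ff}(I,r)-\cN_{ff}(I,r)|&\le K_n(r/\kappa)^{1/8}&&\text{if }\Lambda_n\le r\le\kappa/2,\label{eq:a}\\
\cE_{ff}(I,r)&\le K_n&&\text{if }r\le\kappa/2,\label{eq:b}\\
|S_Jf|&\le K_n\sqrt\kappa\,(|J|/\kappa)^{1/8}&&\text{for all intervals }J\subset I.\label{eq:c}
\end{align}
Indeed, \eqref{eq:goodq} with $\ell=\kappa/2$ gives $|d_{ff}(I,r,\lambda)|\le K_n(\lambda/\kappa)^{1/8}$, after expanding $f$ in the basis. With \eqref{eq:whitney} this proves \eqref{eq:a}. Then \eqref{eq:b} follows, the case $r<\Lambda_n$ being trivial. For \eqref{eq:c} we may take $f\in\cB_n$. If $J$ is dyadic of length $\ell\ge\Lambda_n$, then \eqref{eq:energy} and \eqref{eq:goodq} give
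\[
|S_Jf|^4=\ell^2\cE_{ff}(J,\ell)^2\le K_n\ell^2(\kappa/\ell)^{3/2}=K_n\kappa^2(\ell/\kappa)^{1/2}.
\]
If $\ell<\Lambda_n$, use $|S_Jf|\le\ell$. A general $J$ is, up to an endpoint, a disjoint union of dyadic intervals with at most two of each length. The claim is proved.

Summing \eqref{eq:c} over the differences of the approximants of $g$, we obtain
\begin{equation}\label{eq:holder}
|S_Jg(x)|\le C\sqrt\kappa\,(|J|/\kappa)^{1/8}\qquad(J\subset I).
\end{equation}
Write $\cV=\cV(g)$. The quantity $\cE_{ff}(I,r)^{1/2}$ is a seminorm in $f$. By \eqref{eq:b} and Lemma~\ref{lem:L2} we can fix $n$ such that $f=g^{[n]}$ satisfies $\cV(f)\ge\frac78\cV$, and such that the seminorm of $g-f$ is at most $\frac18\cV$, uniformly in $j,x,r$.

Put $\Lambda=\Lambda_n$. Up to $O(\Lambda^2/r)$, the term $\cN_{ff}(I,r)$ is a Birkhoff average, for the map $\phi_\Lambda$, of the continuous function $\Lambda^{-1}S_{[0,\Lambda]}f\,\overline{S_{[-\Lambda,2\Lambda]}f}$. By Lemma~\ref{lem:L2} the integral of this function is $\int_\R\langle f\circ\phi_t,f\rangle\,dt=\cV(f)^2$. Take $r=\kappa/K$, with $K$ a large fixed power of $2$. By unique ergodicity and \eqref{eq:a}, $\cE_{ff}(I,r)^{1/2}\ge\frac34\cV$ for $j$ large. Hence $\cE_{gg}(I,r)^{1/2}\ge\frac12\cV$.

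So there is $J\subset I$ of length $r$ with $|S_Jg(x)|\ge\frac12\cV\sqrt r$. At one endpoint $t$ of $J$ we have $|S_tg(x)-z|\ge\frac14\cV\sqrt{\kappa/K}$. By \eqref{eq:holder}, half of this bound persists on a subinterval of $J$ whose length is a fixed fraction of $\kappa$.
\end{proof}

\subsection{Time spent near a level}

\begin{prop}\label{prop:occupation}
Let $g\in\cF$ with $\cV(g)>0$. For every $\epsilon>0$ there are $C,\delta>0$ such that, for $T\ge1$,
\[
\int_M\sup_{z\in\C}\Leb\{t\in[0,T]:\ |S_tg(x)-z|<T^{1/2-\epsilon}\}\,d\!\vol(x)\le CT^{1-\delta}.
\]
\end{prop}

\begin{proof}
We may assume that $1/\epsilon\geq2$ is an integer and that $T$ is large. Let $L^{n-1}<T\le L^n$, and let $m$ and $\Omega$ be as in Definition~\ref{def:regular}. Then $m\geq j_0$ and $\theta L^{m/2}\ge T^{1/2-\epsilon}$. Fix $x$ and $z$, and let $W$ be the set of $t\in[0,L^n)$ with $|S_tg(x)-z|<T^{1/2-\epsilon}$.

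Call $[iL^j,(i+1)L^j)$ a cell of generation $j$. Fix an integer $a$ with $L^{-a}\le\theta/2$. A cell of generation $j$ is \emph{porous} if it contains a cell of generation $j-a$ disjoint from $W$. In that case choose one such cell and call it the hole. Suppose that $j\in[m,n)$ is a good scale for $(\phi_tx,X)$. Lemma~\ref{lem:holes}, applied at $\phi_tx$ with the level $z-S_tg(x)$, shows that the cell of generation $j$ containing $t$ is porous.

Let $\beta_j$ be the function equal to $1$ on non-porous cells of generation $j$, to $0$ on the holes, and to $(1-L^{-a})^{-1}$ on the rest of the porous cells. It is constant on cells of generation $j-a$ and has mean $1$ on each cell of generation $j$. So the product of the $\beta_j$, over the $j\in[m,n)$ in one residue class modulo $a$, has mean $1$ on $[0,L^n)$. If $t\in W$ and $\phi_tx\notin\Omega$, one of these $a$ products is at least $(1-L^{-a})^{-c(n-m)/a}$ at $t$. Therefore
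\[
\Leb W\le aL^n(1-L^{-a})^{c(n-m)/a}+\Leb\{t\in[0,L^n):\ \phi_tx\in\Omega\}.
\]
The right hand side does not depend on $z$. Integrate over $x$, and use \eqref{eq:Omega} and $n-m\ge\epsilon n$.
\end{proof}

\subsection{From averages over time to a fixed time}
Let $h=h^\tau$ be any smooth time-change, and let $C_1\geq1$ bound $\tau$ and $1/\tau$. When $u$ is given, we write
\[
f^*(x)=\max_{0\le t\le2C_1u}|S_tf(x)| .
\]
By \eqref{eq:max}, $\|f^*\|_{L^2}\le C\sqrt u\log u$ for $f\in\cF$ and $u\geq2$.

\begin{prop}\label{prop:stretch}
Let $g$ be a smooth function of zero average such that $\cV(g_\nu)>0$ for some $\nu$ with $\omega(\nu)\ne0$. For every $\epsilon>0$ there are $C,\delta>0$ such that
\[
\mu\{x:\ |S_{T(x,u)}g(x)-z|\le u^{1/2-\epsilon}\}\le Cu^{-\delta}\qquad\text{for all }u\ge1,\ z\in\C .
\]
\end{prop}

\begin{proof}
Let $0<\epsilon<\delta_0/10$ and let $u$ be large. It is enough to prove the statement with $5\epsilon$ in place of $\epsilon$. The function $g'=Zg$ belongs to $\cF$, and $\cV(g')>0$. Define
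\[
\Theta(x)=\int_0^{T(x,u)}(Yg+tg')(\phi_tx)\,dt .
\]
The weight $t$ vanishes at the initial point, so that only the far end of the orbit matters when $x$ moves along the flow.

\emph{Step 1: $\mu\{|\Theta|\le u^{3/2-\epsilon}\}\le Cu^{-\delta}$.} Let $v_0=u^{1-\epsilon}$ and $v\in[0,v_0]$. Write $T=T(x,u)$, $y=h_ux$, $t_0=T(x,v)$ and $t_1=T(y,v)$. Then $\Theta(h_vx)$ is the integral of $(Yg+(t-t_0)g')(\phi_tx)$ over $[t_0,T+t_1]$. With all integrands evaluated at $\phi_tx$,
\[
\Theta(h_vx)-\Theta(x)-TS_{t_1}g'(y)=\int_T^{T+t_1}\!\!(t-T)g'-\int_0^{t_0}\!tg'-t_0\int_{t_0}^{T+t_1}\!\!g'+O(v_0).
\]
Integrating by parts, we bound the right hand side by $Cv_0(1+(g')^*(x))$. Outside a set of measure $Cu^{-\delta}$ we have $(g')^*(x)\le u^{1/2+\epsilon/5}$. For such $x$, the inequality $|\Theta(h_vx)|\le u^{3/2-\epsilon}$ implies
\[
|S_{t_1}g'(y)+\Theta(x)/T|\le Cu^{1/2-4\epsilon/5}<(C_1v_0)^{1/2-\epsilon/5}.
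\]
The map $v\mapsto t_1\in[0,C_1v_0]$ is uniformly bi-Lipschitz. By invariance of $\mu$, the measure that we want to bound is the $\mu$-average over $x$ of the proportion of $v\in[0,v_0]$ with $|\Theta(h_vx)|\le u^{3/2-\epsilon}$. The point $y$ also has law $\mu$, and $\mu\le C\vol$. So Proposition~\ref{prop:occupation}, applied to $g'$ at $y$, completes this step.

\emph{Step 2.} Let $\rho=u^{-1-3\epsilon}$ and $x_s=x\exp(sY)$ for $0\le s\le\rho$. For $x$ outside a set of volume $Cu^{-\delta}$,
\[
|\Theta(x)|>u^{3/2-\epsilon},\qquad\mean_{0\le s\le\rho}\big((Z^2g)^*+(Z\tau)^*\big)(x_s)\le u^{1/2+\epsilon}.
\]
Fix such an $x$, and let $T=T(x,u)$ and $P(s)=S_Tg(x_s)$. By \eqref{eq:comm}, $P'(0)=\Theta(x)$ and
\[
|P''(s)|=\Big|\int_0^T\big((Y+tZ)^2g\big)(\phi_tx_s)\,dt\Big|\le Cu^2\big(1+(Z^2g)^*(x_s)\big).
\]
Thus $|P'(s)-P'(0)|\le Cu^{3/2-2\epsilon}$, and $|P(s)-P(s')|\ge\frac12u^{3/2-\epsilon}|s-s'|$ on $[0,\rho]$.

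Similarly, the derivative of $S_T\tau(x_s)$ is at most $Cu(1+(Z\tau)^*(x_s))$. Hence $|S_T\tau(x_s)-u|\le C\sqrt u$, and so $|T(x_s,u)-T|\le C\sqrt u$. By \eqref{eq:GT},
\[
|S_{T(x_s,u)}g(x_s)-P(s)|\le Cu^{(1-\delta_0)/2}\le u^{1/2-5\epsilon}.
\]
It follows that the set of $s\in[0,\rho]$ with $|S_{T(x_s,u)}g(x_s)-z|\le u^{1/2-5\epsilon}$ has diameter at most $8\rho u^{-\epsilon}$. Integrate over $x$, using the invariance of $\vol$ under $x\mapsto x_s$.
\end{proof}

\section{Mixing}\label{sec:mixing}

In this section $X$ satisfies (D1), and we normalize $\int\tau\,d\!\vol=1$.

\subsection{Reduction to comparable times}
Differentiating the identity $S_{T(x,u)}\tau(x)=u$, and using that $\mathrm{Ad}(\exp tX)$ is a polynomial in $t$ of degree less than $k$, we get
\begin{equation}\label{eq:growth}
\|F\circ h_u\|_{C^1}\le C(1+|u|)^k\|F\|_{C^1}.
\end{equation}
By \eqref{eq:GT} applied to $F\tau$, if $\int F\,d\mu=0$, then
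\begin{equation}\label{eq:equi}
\Big|\mean_{0\le a\le A}F\circ h_a\Big|\le CA^{-\delta_0}\|F\|_{C^1}.
\end{equation}
The grouping of times in the next lemma is standard; compare \cite{BEG}.

\begin{lemma}\label{lem:reduction}
Suppose that for all $m,K\ge1$ there are $C,\delta,r>0$ such that
\begin{equation}\label{eq:comparable}
\Big|\int F_0\prod_{i=1}^mF_i\circ h_{u_i}\,d\mu\Big|\le C\Delta^{-\delta}\prod_{i=0}^m\|F_i\|_{C^r}
\end{equation}
whenever $\int F_0\,d\mu=0$ and $0=u_0<\dots<u_m\le\Delta^K$ have gaps at least $\Delta\ge2$. Then $h$ is polynomially mixing of all orders. The case $m=K=1$ alone implies \eqref{eq:polymix} for $m=1$.
\end{lemma}

\begin{proof}
Mollifying the $F_i$ at a scale which is a small negative power of $\Delta$, we may assume $r=1$. This settles $m=1$. Let $m\ge2$, and suppose that \eqref{eq:polymix} holds for at most $m$ functions, with an exponent $\delta\le1$. We may assume that $\Delta\geq2$ is the smallest gap. Put $K_0=(km+1)/\delta$, and list the gaps in increasing order.

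Suppose that two successive terms $D,D'$ of the list satisfy $D'\ge D^{K_0}$. Group the times into runs linked by gaps at most $D$, and multiply the functions of each run. By \eqref{eq:growth} we get at most $m$ functions, at times at least $D'$ apart, and the product of their norms is at most $CD^{km}\prod\|F_i\|_{C^1}$. By induction, the integral factors over the runs up to a relative error $CD^{km}(D')^{-\delta}\le C/\Delta$. Each run has at most $m$ functions, so the induction applies to it as well.

Otherwise $u_m-u_0\le\Delta^K$ with $K$ depending only on $m$ and $K_0$. Split $F_0$ into its mean and a function of mean zero. Use the induction for the first part and \eqref{eq:comparable} for the second.
\end{proof}

\subsection{Shearing of central arcs}

\begin{prop}\label{prop:mixing}
Let $(X,Y)$ be regular. If $\cV(\tau_\nu)>0$ for some $\nu$ with $\omega(\nu)\ne0$, then $h$ is polynomially mixing of all orders.
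\end{prop}

\begin{proof}
We verify \eqref{eq:comparable} for real functions with $\|F_i\|_{C^1}\le1$ and large $\Delta$.

\emph{Step 1: the shear.} Let $\Sigma_u(x)=S_{T(x,u)}(Z\tau)(x)$. Since $Z$ is central, the derivative of $T(\cdot,u)$ along $Z$ is $-\Sigma_u/(\tau\circ h_u)$. Hence
\begin{equation}\label{eq:shear}
Z(F\circ h_u)=(ZF)\circ h_u-\Sigma_u\cdot\frac{d}{du}F\circ h_u,\qquad|Z\Sigma_u|\le(Z^2\tau)^*+C(Z\tau)^* ,
\end{equation}
the second formula being for $u>0$. Put $\epsilon=1/(20K)$, $\rho=\Delta^{-1/4}$ and $U=\Delta^{1/20}$. By Proposition~\ref{prop:stretch} for $g=Z\tau$ and by \eqref{eq:max}, for $x$ outside a set of measure $C\Delta^{-\delta}$ we have, for all $i\ge1$,
\[
|\Sigma_{u_i}(x)|\ge u_i^{1/2-\epsilon}\ge\Delta^{9/20},\qquad\mean_{|r|\le2\rho}|Z\Sigma_{u_i}|(x\exp rZ)\le u_i^{1/2+\epsilon}.
\]
Fix such an $x$ and write $\sigma_i=\Sigma_{u_i}(x)$. Since $u_i^{2\epsilon}\le\Delta^{1/10}$, for $|r|\le2\rho$ and $|v|\le2U$ we get
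\[
|\Sigma_{u_i+v}(x\exp rZ)-\sigma_i|\le CU+C\rho u_i^{1/2+\epsilon}\le C\Delta^{-3/20}|\sigma_i| .
\]
Consider the functions $b_i(r,v)=F_i(h_{u_i+v}(x\exp rZ))$ on this rectangle. By \eqref{eq:shear}, for $i\ge1$ the derivative of $b_i$ along the vector $e_i=(1/\sigma_i,1)$ is $O(\Delta^{-3/20})$. Also $b_0(r,v)=F_0(h_vx)+O(\rho U)$.

\emph{Step 2: elimination of $F_1,\dots,F_m$.} Let $1\le A_1\le\dots\le A_m=\Delta^{1/40}$. For $a_i,a_i'\in[0,A_i]$ define
\[
F^{(0)}=F_0,\qquad F^{(i)}=(F^{(i-1)}\circ h_{a_i})\,(F^{(i-1)}\circ h_{a_i'}).
\]
Let $Q=[0,\rho]\times[0,U]$. A translation by $ae_i$, with $0\le a\le A_i$, changes $b_i$ by $O(\Delta^{-1/8})$. It changes the mean over $Q$ of any function bounded by $1$ by $O(\Delta^{-1/40})$. So if $|b|\le1$, averaging over $a$ and applying Cauchy--Schwarz gives
\[
\Big|\mean_Q b\,b_i\Big|^2\le\mean_{a_i,a_i'}\ \mean_{q\in Q}\ b(q+a_ie_i)\,b(q+a_i'e_i)+C\Delta^{-1/40}.
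\]
The same holds with a product of boundedly many such translates of $b_i$ in place of $b_i$. We replace $b_0$ by $F_0(h_vx)$ and apply this for $i=1,\dots,m$ in turn, using Jensen's inequality between the steps, as for Gowers norms \cite{Go}. The result is
\[
\Big|\mean_Q\prod_{i=0}^mb_i\Big|^{2^m}\le\mean_{0\le v\le U}\ \mean_{a,a'}F^{(m)}(h_vx)+C\Delta^{-1/40}.
\]
The mean over $a_m,a_m'$ of $F^{(m)}$ is a square, so the first term on the right is non-negative at every $x$, including the exceptional ones. The measure $\mu$ is invariant under $h_v$, and its density changes by $O(\rho)$ under $x\mapsto x\exp rZ$. Integrating over $x$, we conclude that
\begin{equation}\label{eq:box}
\Big|\int F_0\prod_{i=1}^mF_i\circ h_{u_i}\,d\mu\Big|^{2^m}\le C\mean_{a,a'}\int F^{(m)}d\mu+C\Delta^{-\delta}.
\end{equation}

\emph{Step 3: conclusion.} For $m=1$, the mean in \eqref{eq:box} is at most $CA_1^{-2\delta_0}$ by \eqref{eq:equi}. This proves \eqref{eq:polymix} for $m=1$, with some exponent $\delta_1<1$.

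For general $m$, define $A_{m-1},\dots,A_0$ by $A_i^{\delta_1}=A_{i-1}^{2k+1}$. By \eqref{eq:growth}, $\|F^{(i-1)}\|_{C^1}\le CA_{i-1}^k$. The case $m=1$ gives
\[
\Big|\int F^{(i)}d\mu\Big|\le\Big|\int F^{(i-1)}d\mu\Big|^2+CA_{i-1}^{2k}(1+|a_i-a_i'|)^{-\delta_1}.
\]
The last term has mean at most $C/A_{i-1}\le C/A_0$. Since $|F^{(i)}|\le1$ and $\int F^{(0)}d\mu=0$, the mean in \eqref{eq:box} is at most $C/A_0$. This is a negative power of $\Delta$.
\end{proof}

\subsection{Lifting to central extensions}
The first half of the next proof is a quantitative form of the wrapping in the fibers of \cite{AFRU}.

\begin{prop}\label{prop:lift}
Let $X$ be regular and let $\tau$ be invariant under the central torus. If the time-change which $\tau$ defines on $M'$ is polynomially mixing of all orders, then so is $h$.
\end{prop}

\begin{proof}
The flow $h$ commutes with the central torus. Let $F=F_\nu$ be smooth, with $\nu\ne0$, and choose $Y$ as in Definition~\ref{def:regular} with $\omega=\omega(\nu)\ne0$. Write $T=T(\cdot,u)$. Since $Z\tau=0$, \eqref{eq:comm} gives
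\[
Y(F\circ h_u)=(YF)\circ h_u+i\omega T\,F\circ h_u-S_T(Y\tau)\cdot(XF/\tau)\circ h_u .
\]
By \eqref{eq:GT}, both $T-u$ and $S_T(Y\tau)$ are $O(u^{1-\delta_0})$. Thus
\[
i\omega u\,F\circ h_u=Y(F\circ h_u)+O(u^{1-\delta_0}\|F\|_{C^1}).
\]
Multiplying by $F'\tau$ and integrating by parts, we get
\[
\Big|\int F\circ h_u\cdot F'\,d\mu\Big|\le C|\omega|^{-1}u^{-\delta_0}\|F\|_{C^1}\|F'\|_{C^1}.
\]
For a general smooth $F$ we sum over $\nu\ne0$ using (D2), at the cost of a $C^r$ norm. The term $\nu=0$ is a correlation on $M'$. By Lemma~\ref{lem:reduction}, \eqref{eq:polymix} holds on $M$ for $m=1$, with an exponent $\delta_1<1$.

For general $m$ it suffices, after summing over characters, to prove \eqref{eq:comparable} when each $F_i$ has a single character and $\|F_i\|_{C^1}\le1$. For $a,a'\in[0,A]$, the functions $H_i=(F_i\circ h_a)\,\overline{(F_i\circ h_{a'})}$ descend to $M'$, and $\|H_i\|_{C^1}\le CA^k$. By invariance of $\mu$ and Cauchy--Schwarz, and then by multiple mixing on $M'$,
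\begin{align*}
\Big|\int\prod_{i=0}^mF_i\circ h_{u_i}\,d\mu\Big|^2&\le\mean_{a,a'}\int\prod_{i=0}^mH_i\circ h_{u_i}\,d\mu\\
&\le\mean_{a,a'}\Big|\int H_0\,d\mu\Big|+CA^{k(m+1)}\Delta^{-\delta}.
\end{align*}
Since $F_0$ has mean zero, the first term is at most $CA^{-\delta_1}$. Take for $A$ a small power of $\Delta$.
\end{proof}

\section{The cohomological equation}\label{sec:cohom}

The next statement is essentially contained in the work of Flaminio and Forni \cite{FF2}. We give a direct proof of the form that we need.

\begin{prop}\label{prop:cohom}
Let $X$ be regular and let $g$ be smooth. If $\cV(g_\nu)=0$ for all $\nu\ne0$, then $g$ is smoothly cohomologous to $g_0$.
\end{prop}

\begin{proof}
Fix $\nu\ne0$, put $f=g_\nu$, and choose $Y$ as in Definition~\ref{def:regular} with $\omega=\omega(\nu)\ne0$. Let $\psi$ be a real even Schwartz function with $2\pi\psi(0)=1$. For $a\in\R$ set
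\[
P_af(x)=\int\psi(y)e^{iay}f(x\exp yY)\,dy .
\]
Translations have polynomially growing $C^r$ norms, so integration by parts gives $\|P_af\|_{C^r}\le C_{r,n}(1+|a|)^{-n}\|f\|_{C^{r+n}}$ for all $r$ and $n$. By Fourier inversion $\int P_af\,da=f$. By \eqref{eq:comm},
\begin{equation}\label{eq:P}
P_0(f\circ\phi_t)=(P_{\omega t}f)\circ\phi_t .
\end{equation}
The integrals
\[
v_\nu=-|\omega|\int_\R S_t(P_{\omega t}f)\,dt,\qquad f^\flat=|\omega|\int_\R P_0(f\circ\phi_t)\,dt
\]
therefore converge in $C^\infty(M)$. Moreover, for each $r$ there is $n$ such that $\|v_\nu\|_{C^r}\le C(1+|\omega|^{-1})^n\|f\|_{C^n}$, with $C$ and $n$ independent of $\nu$. Since $XS_tF=F\circ\phi_t-F$, we have $Xv_\nu=f-f^\flat$.

We claim that $f^\flat=0$. Let $F=P_0f^\flat$. The operator $P_0$ is self-adjoint, so by \eqref{eq:P} the functions $\langle f\circ\phi_t,F\rangle$ and $\langle F\circ\phi_t,F\rangle$ decay rapidly in $t$. In particular $\cV(F)<\infty$, and
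\[
|\omega|^{-1}\|f^\flat\|_{L^2}^2=\int_\R\langle f\circ\phi_t,F\rangle\,dt=\lim_{T\to\infty}\frac{\langle S_Tf,S_TF\rangle}T\le\cV(f)\cV(F)=0 .
\]
By (D2), the series $v=\sum_{\nu\ne0}v_\nu$ converges in $C^\infty(M)$, and $Xv=g-g_0$.
\end{proof}

\section{Non-triviality and polynomial mixing}\label{sec:proofs}

Let $M=M_k\to M_{k-1}\to\dots\to M_1$ be the successive quotients by central tori. Suppose that $X$ is regular on $M$, and let $\tau>0$ be smooth. Then we have the following alternative.
\begin{itemize}
\item[(A)] $\cV(\tau_\nu)>0$ for some $\nu\ne0$. In this case $h^\tau$ is polynomially mixing of all orders, by Proposition~\ref{prop:mixing}.
\item[(B)] $\tau$ is smoothly cohomologous to the positive function $\tau_0$ on $M_{k-1}$, by Proposition~\ref{prop:cohom}. In this case $h^\tau$ is smoothly conjugate to $h^{\tau_0}$. By Proposition~\ref{prop:lift}, it is polynomially mixing of all orders as soon as the time-change defined by $\tau_0$ on $M_{k-1}$ is.
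\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:regular}, almost every $X$ projects to a regular vector on each $M_j$, $j\ge2$. Fix such an $X$. Clearly $(4)\Rightarrow(3)\Rightarrow(2)$. A smoothly trivial time-change is conjugate to a nilflow, which has non-constant eigenfunctions, so $(2)\Rightarrow(1)$.

Assume (1), and apply the alternative on $M_k,M_{k-1},\dots$ in turn. If (B) occurred at every level, $\tau$ would be smoothly cohomologous to a function on the torus $M_1$. By (D1) and Fourier series, it would then be smoothly cohomologous to a constant. So (A) occurs at some level, after (B) at all higher levels, and (4) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stretch}]
Take $X$ as above. By Proposition~\ref{prop:cohom} and the same descent, $g$ is smoothly cohomologous to a function $\tilde g$ on some $M_j$, $j\ge2$, such that $\cV(\tilde g_\nu)>0$ for some $\nu\ne0$. We have $S_Tg=S_T\tilde g+O(1)$. Subtract the mean of $\tilde g$ and apply Proposition~\ref{prop:stretch} with $\tau=1$.
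\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:skew}]
The suspension of $\mathsf T_\alpha$ with roof $1$ is a nilflow on the quotient $M$ of $\R^d\rtimes\R$ by $\Z^d\rtimes\Z$, where $\R$ acts by the real powers of the linear part of $\mathsf T_\alpha$; see \cite{Ra1}. The ideal $\R^d$ is abelian, and $\operatorname{ad}X$ acts on it as a single nilpotent Jordan block. For $j\geq2$, the quotient $M_j$ is the suspension of the skew-shift of $\T^j$, and its central torus is a circle. The projection of $X$ to $M_1$ is $(1,\alpha)$.

Let $\psi\ge0$ be smooth, supported in $(0,1)$ and of integral $1$, and let $0<c<\min\Phi$. The special flow under $\Phi$ is the time-change defined by
\[
\tau(\phi_tx)=c+(\Phi(x)-c)\psi(t),\qquad x\in\T^d,\ 0\le t\le1 .
\]
If $\tau$ is smoothly cohomologous to a function on $M_2$, then, integrating between returns to $\T^d$, we see that $\Phi$ is smoothly cohomologous to a function of $(x_1,x_2)$. The same holds for constants.

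Let $\alpha$ be Diophantine. By Borel--Cantelli, $\theta X$ satisfies (D1) for almost every $\theta>0$. We replace $(X,\tau)$ by $(\theta X,\theta\tau)$, which leaves $h$ unchanged. On $M_j$, $j\ge3$, let $Y'$ be the $(j-2)$-th basis vector of $\R^j$ and let $Y=[Y',X]$. Then $[Y',Y]=0$, and $Z=[Y,X]$ spans the center. Condition (D2) is automatic, and $X$ is regular on $M_j$ by Proposition~\ref{prop:regular}. The alternative, applied on $M_d,\dots,M_3$, proves the first claim.

On the Heisenberg nilmanifold $M_2$, the conclusion of Theorem~\ref{thm:main} is unaffected by rescaling $X$ or by conjugating it. The conjugates of a non-central $X$ fill $X+\g_2$. So the conclusion holds on $M_2$ for almost every $\alpha$. Together with (A) and (B), this proves the second claim.
\end{proof}

\begin{rem}
In the last proof, apply Proposition~\ref{prop:stretch} with constant $\tau$ to the function $g(\phi_tx)=e^{2\pi ix_d}\psi(t)$. This shows that for $d\ge3$, every Diophantine $\alpha$ and every $\epsilon>0$, the Weyl sum
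\[
\sum_{0\le n<N}\exp2\pi i\Big(\alpha\binom nd+x_1\binom n{d-1}+\dots+x_{d-1}n+x_d\Big)
\]
has modulus at least $N^{1/2-\epsilon}$ outside a subset of $\T^d$ of measure $O(N^{-\delta})$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{At} J.~S.~Athreya. Quantitative recurrence and large deviations for Teichm\"uller geodesic flow. \emph{Geom. Dedicata} 119: 121--140, 2006.

\bibitem{AGH} L.~Auslander, L.~Green and F.~Hahn. \emph{Flows on homogeneous spaces}. Princeton University Press, 1963.

\bibitem{AFRU} A.~Avila, G.~Forni, D.~Ravotti and C.~Ulcigrai. Mixing for smooth time-changes of general nilflows. \emph{Adv. Math.} 385, 2021. arXiv:1905.11628.

\bibitem{AFU} A.~Avila, G.~Forni and C.~Ulcigrai. Mixing for time-changes of Heisenberg nilflows. \emph{J. Differential Geom.} 89: 369--410, 2011.

\bibitem{BEG} M.~Bj\"orklund, M.~Einsiedler and A.~Gorodnik. Quantitative multiple mixing. \emph{J. Eur. Math. Soc.} 22: 1475--1529, 2020.

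\bibitem{Co} A.~C\'ordoba. Geometric Fourier analysis. \emph{Ann. Inst. Fourier} 32: 215--226, 1982.

\bibitem{EMM} A.~Eskin, G.~Margulis and S.~Mozes. Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture. \emph{Ann. of Math.} 147: 93--141, 1998.

\bibitem{Fe} C.~Fefferman. A note on spherical summation multipliers. \emph{Israel J. Math.} 15: 44--52, 1973.

\bibitem{FF1} L.~Flaminio and G.~Forni. Equidistribution of nilflows and applications to theta sums. \emph{Ergodic Theory Dynam. Systems} 26: 409--433, 2006.

\bibitem{FF2} L.~Flaminio and G.~Forni. On the cohomological equation for nilflows. \emph{J. Mod. Dyn.} 1: 37--60, 2007.

\bibitem{FK1} G.~Forni and A.~Kanigowski. Time-changes of Heisenberg nilflows. \emph{Ast\'erisque} 416, 2020. arXiv:1711.05543.

\bibitem{FK2} G.~Forni and A.~Kanigowski. Multiple mixing and disjointness for time changes of bounded-type Heisenberg nilflows. \emph{J. \'Ec. polytech. Math.} 7, 2020. arXiv:1810.13319.

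\bibitem{FU} G.~Forni and C.~Ulcigrai. Time-changes of horocycle flows. \emph{J. Mod. Dyn.} 6: 251--273, 2012.

\bibitem{Go} W.~T.~Gowers. A new proof of Szemer\'edi's theorem. \emph{Geom. Funct. Anal.} 11: 465--588, 2001.

\bibitem{GT} B.~Green and T.~Tao. The quantitative behaviour of polynomial orbits on nilmanifolds. \emph{Ann. of Math.} 175: 465--540, 2012.

\bibitem{GMW} L.~Guth, D.~Maldague and H.~Wang. Improved decoupling for the parabola. \emph{J. Eur. Math. Soc.} 26, 2024.

\bibitem{KL} A.~Kanigowski and M.~Lema\'nczyk. Spectral theory of dynamical systems. arXiv:2006.11616.

\bibitem{KR} A.~Kanigowski and D.~Ravotti. Multiple mixing for parabolic systems. arXiv:2410.13686.

\bibitem{KoR} P.~Koskela and S.~Rohde. Hausdorff dimension and mean porosity. \emph{Math. Ann.} 309: 593--609, 1997.

\bibitem{Ma} B.~Marcus. Ergodic properties of horocycle flows for surfaces of negative curvature. \emph{Ann. of Math.} 105: 81--105, 1977.

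\bibitem{Ra1} D.~Ravotti. Mixing for suspension flows over skew-translations and time-changes of quasi-abelian filiform nilflows. \emph{Ergodic Theory Dynam. Systems} 39, 2019. arXiv:1706.09385.

\bibitem{Ra2} D.~Ravotti. Polynomial mixing for time-changes of unipotent flows. arXiv:2011.11213.

\bibitem{TVV} T.~Tao, A.~Vargas and L.~Vega. A bilinear approach to the restriction and Kakeya conjectures. \emph{J. Amer. Math. Soc.} 11: 967--1000, 1998.

\end{thebibliography}

\end{document}
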